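\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\AJ}{\mathcal A}
\newcommand{\size}{\mathcal S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\renewcommand{\div}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Computing zeta functions of superelliptic curves\\ with few branch points in polynomial time}
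\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The homology of a complex curve is described by its period matrix. Over a
finite field $\F_q$ this role is played by the Frobenius endomorphism, whose
characteristic polynomial gives the zeta function. Periods and zeta functions
enter the two sides of the Birch and Swinnerton-Dyer formula, and the zeta
function also gives the group orders needed in cryptography.

Molin and Neurohr \cite{MN} obtain all periods of a superelliptic curve
$y^m=f(x)$, with $f$ separable of degree $n$, by integrating along only $n-1$
paths. The reason is that $n-1$ cycles generate the homology under the deck
group, however large $m$ and the genus may be. We show that the same feature
governs the cost of the zeta function, where it makes the difference between
exponential and polynomial time.

\subsection{Existing algorithms}

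The central open problem in point counting on curves is to compute the zeta
function in time polynomial in both the genus $g$ and $\log q$. There is a
quantum algorithm \cite{KedQ}, and the answer can be certified by an
Arthur--Merlin protocol \cite{RSV}.

The $p$-adic methods \cite{Ked,Har} are polynomial in $g$ but exponential in
$\log p$, where $p$ is the characteristic. For superelliptic curves they cost
about $p^{1/2}$ \cite{ABCMT}. They become polynomial in $\log p$ only on average
over all reductions, up to a bound, of a curve over $\Q$ \cite{Har,Sut}.

The $\ell$-adic methods \cite{Sch,Pila,AH,AGS} are polynomial in $\log q$ but at
least exponential in $g$, since the Jacobian has $\ell^{2g}$ points of order
dividing $\ell$. Real multiplication splits this group into small pieces
\cite{GKS}. In this way Abelard \cite{Abe} reaches expected time
$O((\log q)^{9+\varepsilon})$ for hyperelliptic curves of any fixed genus with
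explicit real multiplication, in large characteristic. As he points out, the
implied constant is still exponential in $g$. The pieces are small, but they
are found by solving polynomial systems in at least $g$ unknowns.

Two special situations are better understood. For quotients of Fermat curves
the Frobenius eigenvalues are Jacobi sums, which can be approached through
complex multiplication and lattice reduction \cite{BK}. For modular curves,
Couveignes and Edixhoven \cite{EC} and Bruin \cite{Bru} compute the small pieces
cut out by Hecke operators in polynomial time, using height bounds from Arakelov
theory. Neither approach covers, for instance, the family $y^m=x(x-1)(x-a)$.

\subsection{Main results}

All our algorithms are deterministic, and all implied constants are absolute.

\begin{thm}\label{thm:super}
Let $C$ be a superelliptic curve $y^m=f(x)$ over $\F_q$, where $f$ has $n$
distinct roots (see Definition~\ref{def:super}). The zeta function of $C$ can be
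computed in
\[ (mn\log q)^{O(n)} \text{ bit operations.} \]
\end{thm}

For separable $f$ of fixed degree $n\ge3$ the genus is proportional to $m$. The
running time is then polynomial in both $g$ and $\log q$, for families with
$n-3$ moduli or more, and no unproved hypothesis is needed.

More generally, for any Galois cover of curves the exponent depends only on the
degree of the $L$-function one asks for. In the next two statements the curve is
given by a projective model of degree $d$ (Definition~\ref{def:model}).

\begin{thm}\label{thm:artin}
Let $G$ be a group of $m$ automorphisms of a curve $C$ over $\F_q$, given by
matrices over $\F_q$ acting on a model of degree $d$. Let $\rho$ be an
irreducible complex representation of $G$, given by its character. Given a
bound $r\ge1$ for the degree of the Artin $L$-function $L(\rho,T)$, this
polynomial can be computed exactly in $(dm\log q)^{O(r)}$ bit operations.
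\end{thm}

\begin{thm}\label{thm:rm}
Let $C$ be a curve over $\F_q$ with a model of degree $d$ and Jacobian $J$. Let
$\mathcal F=\prod\mathcal F_i\subset\End(J)\otimes\Q$ be a product of totally
real fields containing the identity of $J$, and let $J\sim\prod J_i$ be the
corresponding decomposition. Suppose we are given a basis of $\mathcal F$
consisting of explicit correspondences over $\F_q$ (Definition~\ref{def:corr}),
its multiplication table, of bit size $b$, and an integer $r$ with
$2\dim J_i\le r[\mathcal F_i:\Q]$ for all $i$. There is an algorithm that
computes the zeta function of $C$. It uses $(db\log q)^{O(r)}$ bit operations if
the Dedekind zeta functions of the $\mathcal F_i$ satisfy the Riemann hypothesis.
\end{thm}

Real multiplication in the usual sense is the case $r=2$. For the hyperelliptic
curves $y^2=D_m(x)+c$, the main example of \cite{Abe}, we obtain time polynomial
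in $g$ and $\log q$ unconditionally (Corollary~\ref{cor:ttv}). We also evaluate
character sums $\sum_x\chi(f(x))$ in time polynomial in $\log q$ and the order
of $\chi$, when $f$ has boundedly many distinct roots (Corollary~\ref{cor:sums}).
The problem for curves with no extra endomorphisms remains open.

\subsection{Origin of the ideas}

The three theorems come from Theorem~\ref{thm:core}. For an explicit
endomorphism $\beta$, it computes Frobenius on $V=\beta(J[\ell])$ in time
polynomial in the order of $V$ and the size of the input. We do not solve
equations for $V$. Instead we apply $\beta/\ell$ to the Abel--Jacobi map. This
gives a multivalued map from $C$ to $J$ whose branches differ by the elements of
$V$. One branch is easy to expand as a power series, because division by $\ell$
is unique in the formal group. That series is algebraic of small degree, so
finitely many of its terms determine all the other branches.

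To our knowledge this way of reaching torsion points is new. The other
ingredients are not. Working modulo small primes is Schoof's idea \cite{Sch},
and splitting the torsion along ideals is done in \cite{EC,GKS,Abe}. The
principle of approximating a small piece of a large Jacobian and then
recognizing it is from \cite{EC}. Single-valued maps from a curve to a Jacobian
are recovered from power series in \cite{CE,CMSV}. Our group law is a variant of
Khuri-Makdisi's \cite{KM}, which Mascot \cite{Mas} has used over local rings. We
avoid factoring polynomials by dynamic evaluation \cite{D5}.

\subsection{Structure of the paper}

Section~\ref{sec:aj} fixes notation and recalls the classical facts we use.
Section~\ref{sec:super} makes them explicit for superelliptic curves. In
Section~\ref{sec:strategy} we state the theorem on torsion and construct the
cover on which it rests. Section~\ref{sec:codes} provides coordinates on the
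Jacobian, and Section~\ref{sec:cover} contains the algorithm.
Section~\ref{sec:aspects} constructs its auxiliary data. The main results are
deduced in Section~\ref{sec:zeta}, and examples and an outlook follow.

\section{The Abel--Jacobi map}\label{sec:aj}

\subsection{Curves and their models}

Let $k=\F_q$ have characteristic $p$ and be given by an irreducible polynomial
over $\F_p$. Curves are smooth, projective and geometrically connected. Our
curve $C/k$ has genus $g\ge1$, since there is nothing to compute in genus zero.

\begin{defn}\label{def:model}
A \emph{model of degree $d$} of $C$ is an embedding $C\subset\P^{h-1}$ over $k$
by the complete linear system of a line bundle $L$ of degree $d\ge2g+2$, so that
$h=d-g+1$. It is given by a basis of the quadrics in $X_0,\dots,X_{h-1}$ that
vanish on $C$.
\end{defn}

By \cite[Theorem 6]{MumQ}, the multiplication map
\begin{equation}\label{eq:mumford}
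 H^0(M)\otimes H^0(M')\longrightarrow H^0(M\otimes M')
\end{equation}
is surjective if $\deg M\ge2g+1$ and $\deg M'\ge2g$. By \cite{SD}, the quadrics
generate the homogeneous ideal of a model. So for bounded $i$ the spaces
$H^0(L^i)$ and their products are obtained by linear algebra.

Every curve over $k$ has a model of degree $2g+2$. If a group of order $m$ acts,
the tensor product of the translates of $L$ gives a model of degree $m(2g+2)$ on
which the group acts by projective transformations. Passing from a plane equation
to a model is a Riemann--Roch computation \cite{Hess}.

\subsection{Theta divisors and correspondences}\label{ssec:theta}

Let $J$ be the Jacobian of $C$. We identify its points with line bundles of
degree zero. A point $P_0\in C(K)$ over an extension $K/k$ defines the
Abel--Jacobi map
\[ \AJ:C_K\longrightarrow J_K,\qquad P\longmapsto[P-P_0]. \]
We use the following standard facts \cite{Mil,MumAV,Pol}.
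\begin{itemize}
\item For a prime $\ell\ne p$, the \'etale cover
$\{(P,z)\in C\times J:\ell z=\AJ(P)\}$ of $C_K$ is geometrically connected
\cite[\S9]{Mil}.
\item For a line bundle $\mathcal N$ of degree $g-1$, the divisor
$\Theta_{\mathcal N}=\{z:H^0(\mathcal N\otimes z)\ne0\}$ is a translate of the
theta divisor. It is locally defined by the determinant of any square matrix
that computes the cohomology of the family $\mathcal N\otimes z$. The bundle
$\OO(\Theta_{\mathcal N})$ is the inverse of the determinant of cohomology.
\item For a morphism $\varphi$ from a curve $Y$ to $J$, put
$\norm\varphi^2=\deg\varphi^*\OO(\Theta_{\mathcal N})$. This does not depend on
$\mathcal N$. By ampleness and the theorem of the cube it is a nonnegative
quadratic form in $\varphi$. In particular
$\norm{\varphi+\psi}\le\norm\varphi+\norm\psi$ and
$\norm{a\varphi}=|a|\,\norm\varphi$ for $a\in\Z$.
\end{itemize}

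\begin{defn}\label{def:corr}
An \emph{explicit correspondence} over $K$ is an effective divisor $\Gamma$ on
$(C\times C)_K$ that contains no fibre of either projection, given by at most
$h^2$ bilinear forms in $(X,X')$ that cut it out as a subscheme of $C\times C$.
We write $\Gamma(P)$ for its restriction to $\{P\}\times C$, and $[\Gamma]$ for
the endomorphism of $J_K$ with $[\Gamma]\AJ(P)=[\Gamma(P)-\Gamma(P_0)]$.
\end{defn}

The graph of an automorphism given by a matrix $\sigma$ is explicit: take the
forms $(\sigma X)_aX'_b-(\sigma X)_bX'_a$.

\begin{lemma}\label{lem:norm}
An explicit correspondence satisfies $\norm{[\Gamma]\circ\AJ}\le d$, and has
degree at most $d$ over each factor.
\end{lemma}

\begin{proof}
Let $d_1=\Gamma\cdot(\{P\}\times C)$ and $d_2=\Gamma\cdot(C\times\{P\})$. The
bundle $(L\boxtimes L)(-\Gamma)$ is globally generated. Hence $d_1,d_2\le d$,
and its self-intersection $2d^2-2d(d_1+d_2)+\Gamma^2$ is nonnegative. Let
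$\mathcal M$ be $\OO(\Gamma)$ twisted by a bundle of degree $g-1-d_1$ from the
second factor. By Grothendieck--Riemann--Roch, its determinant of cohomology
along the first projection has degree
\[ \tfrac12\,\mathcal M\cdot(\mathcal M-\pr_2^*\omega_C)=\tfrac12\Gamma^2-d_1d_2 .\]
Therefore
$\norm{[\Gamma]\circ\AJ}^2=d_1d_2-\tfrac12\Gamma^2\le(d-d_1)(d-d_2)\le d^2$.
\end{proof}

\subsection{Frobenius}\label{ssec:frob}

Write $F$ for the $q$-power Frobenius on $C$ and $\pi$ for that on $J$. By Weil's
theorems the zeta function is $P_C(T)/((1-T)(1-qT))$, where
\[ P_C(T)=\det(1-T\pi\mid T_\ell J)\in\Z[T] \]
has inverse roots of absolute value $\sqrt q$. Its coefficients are thus at most
$(4q)^g$ in absolute value.

Let $G$ be a group of $m$ automorphisms defined over $k$. An irreducible
representation $\rho$ of $G$ can be realized over $\Q(\zeta_m)$, where
$\zeta_m=e^{2\pi i/m}$. For any embedding of this field in $\overline\Q_\ell$, put
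\[ L(\rho,T)=\det\bigl(1-T\pi\mid\Hom_G(\rho,T_\ell J\otimes\overline\Q_\ell)\bigr). \]
For trivial $\rho$ this is $P_{C/G}$. Otherwise it is the Artin $L$-function,
and the Lefschetz formula gives
\begin{equation}\label{eq:artin}
 \log L(\rho,T)=\sum_{j\ge1}\frac{T^j}{j}\cdot\frac1m\sum_{\sigma\in G}
 \Tr\rho(\sigma)\,\#\{P\in C(\bar k):F^jP=\sigma P\}.
\end{equation}
In both cases $L(\rho,T)$ lies in $\Z[\zeta_m][T]$, divides $P_C$, and is
independent of $\ell$ and of the embedding.

\section{Superelliptic curves}\label{sec:super}

\subsection{Definition and model}

\begin{defn}\label{def:super}
A \emph{superelliptic curve} over $k$ is the curve defined by an absolutely
irreducible equation
\[ y^m=f(x)=c_f\prod_{i=1}^{m-1}f_i(x)^i, \]
where $m\ge2$ is prime to $p$ and the $f_i\in k[x]$ are monic, squarefree and
pairwise coprime. We put $n=\sum\deg f_i$.
\end{defn}

The $f_i$ are obtained from $f$ by squarefree decomposition. The map $x$ has at
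most $n+1$ branch points, so $2g\le(m-1)(n-1)$. A primitive $m$-th root of unity
$\zeta\in\bar k$ defines the automorphism $\sigma(x,y)=(x,\zeta y)$. We do not
assume that $\zeta\in k$.

\begin{prop}\label{prop:model}
A model of degree $mn$, on which $\sigma$ acts by a diagonal matrix of powers of
$\zeta$, can be computed in $(mn\log q)^{O(1)}$ bit operations.
\end{prop}

\begin{proof}
Take $L=\OO(n\,x^*\infty)$, which has degree $mn\ge2g+2$. For $0\le j<m$ put
\[ y_j=y^j\Big/\prod_if_i^{\lfloor ij/m\rfloor},\qquad
 \delta_j=\sum_i\bigl(ij/m-\lfloor ij/m\rfloor\bigr)\deg f_i. \]
Since $H^0(L)\otimes\bar k$ is stable under $\sigma$, the space $H^0(L)$ is the
sum of its intersections with the $k(x)y_j$. A function $u(x)y_j$ is regular
above the affine line exactly when $u$ is a polynomial. It then lies in $H^0(L)$
exactly when $\deg u+\delta_j\le n$. So the $x^ay_j$ with $a\ge0$ and
$a+\delta_j\le n$ form a basis. The quadrics are the linear relations among their
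pairwise products.
\end{proof}

\subsection{Eigenspaces}

The following classical count corresponds to the $n-1$ generating cycles of
\cite{MN}.

\begin{lemma}\label{lem:eigen}
Let $\sigma$ be an automorphism of order $m$ prime to $p$ of a curve over
$\bar k$. Suppose that the quotient has genus $g'$ and that there are $b'$
branch points. Let $\ell\ne p$ be a prime with $\ell\equiv1\bmod m$. The
eigenspace of $\sigma$ in $J[\ell]$ has dimension $2g'$ for the eigenvalue $1$,
and at most $2g'-2+b'$ for any other eigenvalue. For a superelliptic curve all
eigenspaces have dimension at most $n-1$.
\end{lemma}

\begin{proof}
The character of $G=\langle\sigma\rangle$ on $T_\ell J$ is
\[ 2\cdot\mathbf 1+(2g'-2+b')\,\mathrm{reg}_G-\sum_x\Ind_{G_x}^G\mathbf 1, \]
where $x$ runs over the branch points and $G_x$ is the inertia group. Indeed,
this is the Riemann--Hurwitz formula at the identity and the Lefschetz formula at
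the other elements, whose fixed points are simple. The eigenspace decomposition
is defined over $\Z_\ell$, so it reduces modulo $\ell$.
\end{proof}

\section{Strategy for the torsion}\label{sec:strategy}

\subsection{The theorem on torsion}

Until the end of Section~\ref{sec:cover} we work over a finite extension $K$ of
$k$. An \emph{operation} is an arithmetic operation or zero test in $K$, or a bit
operation. The input is a model of $C$ of degree $d$, explicit correspondences
$\Gamma_1,\dots,\Gamma_w$ over $K$, a prime $\ell\ne p$ and integers
$0\le c_i<\ell$. We put
\[ \beta=\sum_ic_i[\Gamma_i],\qquad V=\beta\bigl(J[\ell](\bar K)\bigr). \]
We are also given integers $r,\kappa\ge1$ with $\dim V\le r$ and $\pi^\kappa V=V$.
The size of the problem is
\[ \size=d\,w\,\kappa\,\ell^r\log q. \]

For the moment we assume that the following auxiliary data are available. They
are constructed in Section~\ref{sec:aspects}.
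\begin{itemize}
\item[(A1)] Distinct points $Z_1,\dots,Z_s\in C(K)$ with $s>5d$ and
$FZ_j=Z_{j+1}$, the indices being taken modulo $s$.
\item[(A2)] A point $P_0\in C(K)$ such that no $\Gamma_i(P_0)$ contains a $Z_j$.
\item[(A3)] At least $(s\size)^{c_0}$ distinct elements of $K$, where $c_0$ is a
sufficiently large absolute constant.
\end{itemize}

\begin{thm}\label{thm:core}
Given these data, $\det(1-T\pi^\kappa\mid V)\in\F_\ell[T]$ can be computed in
$(s\size)^{O(1)}$ operations.
\end{thm}

\subsection{The division cover}

\begin{prop}\label{prop:cover}
There is a curve $Y\subset(C\times J)_K$ through $\eta_0=(P_0,0)$ whose
projections $\pr:Y\to C_K$ and $Q:Y\to J_K$ have the following properties.
\begin{itemize}
\item[(i)] $\ell Q=\beta\circ\AJ\circ\pr$.
\item[(ii)] The map $\pr$ is \'etale, and $Q$ maps each of its geometric fibres
bijectively to a coset of $V$.
\item[(iii)] $\norm Q^2\le\ell^rw^2d^2$.
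\end{itemize}
\end{prop}

\begin{proof}
The map $(P,z)\mapsto(P,\beta z)$ is a morphism
\[ \{(P,z):\ell z=\AJ(P)\}\longrightarrow\{(P,z):\ell z=\beta\AJ(P)\} \]
of finite \'etale covers of $C_K$. Let $Y$ be its image. It is open and closed
in the target, and it is geometrically connected because the source is. It
contains $\eta_0$, and its fibres are the sets $\beta(z+J[\ell])=\beta z+V$.
This proves (i) and (ii). By (i) and Lemma~\ref{lem:norm},
\[ \ell^2\norm Q^2=\#V\cdot\norm{\beta\circ\AJ}^2\le\ell^r(w\ell d)^2. \qedhere \]
\end{proof}

Thus $Y$ and its map to $J$ have degree polynomial in $\size$, although the
cover used to define them has degree $\ell^{2g}$. The algorithm has three steps:
\begin{enumerate}
\item expand $Q$ at $\eta_0$ to polynomially many terms;
\item recover the function field of $Y$ from this expansion;
\item specialize, and obtain $V$ as the set of differences within a fibre of $\pr$.
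\end{enumerate}
For this we need a group law on $J$ that works over truncated power series, and
polynomially many coordinates on $J$, each with a small divisor of poles.

\section{Coordinates on the Jacobian}\label{sec:codes}

\subsection{Codes}

Let $R$ be a noetherian local $K$-algebra and let $M$ be a line bundle on $C_R$.
Choosing trivializations of $M$ along $Z_1,\dots,Z_s$ gives an evaluation map
$\ev:H^0(M)\to R^s$. Suppose that $2g\le\deg M<s$. Then $H^0(M)$ is free,
commutes with base change and generates $M$. The map $\ev$ is injective modulo
the maximal ideal, so it identifies $H^0(M)$ with a direct summand of $R^s$. We
call this summand a \emph{code} of $M$. Other trivializations rescale the
coordinates by units.

We multiply in $R^s$ componentwise. For submodules $W,W'$, let $WW'$ be the span
of the products, and let $(W':W)=\{a\in R^s:aW\subset W'\}$.

\begin{lemma}\label{lem:codes}
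Let $W'$ be a code of $M'$, and let $M$ be a line bundle, trivialized along the
$Z_j$, with $\deg M+\deg M'<s$.
\begin{itemize}
\item[(i)] If $\deg M\ge2g+1$ and $W$ is its code, then $WW'$ is a code of
$M\otimes M'$.
\item[(ii)] If a submodule $H\subset H^0(M)$ generates $M$, then
$(W':\ev H)=\ev H^0(M'\otimes M^{-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:mumford} and Nakayama's lemma. In (ii) the right
side is clearly contained in the left. Conversely, let $a\cdot\ev H\subset W'$.
For $v\in H$, let $\phi(v)\in H^0(M')$ be the section with values $a\ev(v)$. For
$v,v'\in H$, the sections $v'\phi(v)$ and $v\phi(v')$ of $M\otimes M'$ have the
same values. They are equal, since $2g\le\deg(M\otimes M')<s$. So the quotients
$\phi(v)/v$, each defined where $v$ generates $M$, glue to a section of
$M'\otimes M^{-1}$. Its vector of values is $a$.
\end{proof}

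\subsection{The group law}

By a code $W_z$ of a point $z\in J(R)$ we mean a code of $L\otimes z$. For $W_0$
we take the row span of the $h\times s$ matrix whose columns are homogeneous
coordinates of the $Z_j$.

\begin{prop}\label{prop:law}
Let $\Omega$ be an extension field of $K$ and let $R=\Omega[t]/(t^N)$ with
$N\ge1$. Each of the following tasks takes $(sN\log q)^{O(1)}$ operations in
$\Omega$, points of $J$ being represented by codes.
\begin{itemize}
\item[(i)] Compute $z+z'-z''$ from $z,z',z''\in J(R)$.
\item[(ii)] Compute $[\Gamma_i]\AJ(P)$ from a point $P\in C(R)$ that reduces to
$P_0$.
\item[(iii)] Decide whether $z\in J(\Omega)$ is zero.
\item[(iv)] For $\Omega=\bar K$, compute $\pi z$ from $z\in J(\Omega)$.
\end{itemize}
\end{prop}

\begin{proof}
We store submodules of $R^s$ as subspaces of $\Omega^{sN}$. Both constructions of
Lemma~\ref{lem:codes} are then linear algebra over $\Omega$. The hypothesis on
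degrees holds in each use below, because $s>5d$.

(i) The module $(W_zW_{z'}:W_{z''})$ is a code of $z+z'-z''$.

(ii) Substitute $P$ for the first variable in the forms defining $\Gamma_i$. This
gives a submodule $H_P\subset H^0(L)\otimes R$ that generates $L(-\Gamma_i(P))$.
By (A2) the divisor $\Gamma_i(P)$ misses the $Z_j$, so the trivializations of
$L$ also trivialize this bundle. Therefore $W'=(W_0^3:\ev H_P)$ is a code of
$L^2(\Gamma_i(P))$, and $W=(W_0^2:\ev H_{P_0})$ is a code of $L(\Gamma_i(P_0))$.
These bundles have degrees at most $3d$ and $2d$. The required code is $(W':W)$.

(iii) The space $(W_z:W_0)\cong H^0(z)$ is nonzero exactly when $z=0$.

(iv) The $q$-power automorphism of $\bar K$ fixes $L$, and it carries $z$ to
$\pi z$ and $Z_j$ to $Z_{j+1}$. So we raise all entries to the $q$-th power and
shift the coordinates cyclically.
\end{proof}

\subsection{Normal form along a spanning tree}

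Codes are defined only up to rescaling, and we now remove this ambiguity. Choose
a set $I\subset\{1,\dots,s\}$ of $h$ coordinates onto which $W_0\subset K^s$
projects isomorphically. Then $W_0$ is the row span of a matrix
$(a^0_{ij})_{i\in I,\,1\le j\le s}$ whose columns in $I$ form the identity.
Consider the graph on $\{1,\dots,s\}$ in which $i\in I$ is joined to $j\notin I$
when $a^0_{ij}\ne0$.

This graph is connected. Indeed, the indicator vector of a component multiplies
each row to itself or to zero. It therefore lies in $(W_0:W_0)=\ev H^0(\OO_C)$,
which consists of the constant vectors. Fix a spanning tree $\mathcal T$.

For a set $I'$ of $h$ indices, the bundle $L(-\sum_{j\in I'}Z_j)$ has degree
$g-1$. Let $\Theta_{I'}$ be its theta divisor. The evaluation map of
$H^0(L\otimes z)$ at the points of $I'$ computes the cohomology of
$L(-\sum_{j\in I'}Z_j)\otimes z$. So $\Theta_{I'}$ is locally defined by the
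$I'$-minor $p_{I'}$ of a basis of $W_z$. Write $I_{ij}=(I\setminus\{i\})\cup\{j\}$
and put
\[ \Sigma=\Theta_I+\sum_{(i,j)\in\mathcal T}\Theta_{I_{ij}},\qquad
 U=J_K\setminus\Sigma. \]
The divisor $\Sigma$ is a sum of $s$ translates of the theta divisor, and
$0\in U$.

\begin{prop}\label{prop:normal}
Let $R$ be a noetherian local $K$-algebra and let $z\in U(R)$. There is a unique
matrix $(a_{ij}(z))$ whose rows span a code of $z$, whose columns in $I$ form the
identity, and whose entries on the edges of $\mathcal T$ equal $1$. The $a_{ij}$
are rational functions in $H^0(J_K,\OO(\Sigma))$, and they separate the points of
$U$ over any field.
\end{prop}

\begin{proof}
Since $p_I$ is a unit, a code of $z$ has a unique basis with the identity in the
columns $I$. Its other entries are $\pm p_{I_{ij}}/p_I$, and those on
$\mathcal T$ are units. Rescaling the coordinates by units $\gamma_j$ multiplies
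the entry $(i,j)$ by $\gamma_j/\gamma_i$. Since $\mathcal T$ is a spanning tree,
exactly one choice of $\gamma$, up to a common factor, makes all entries on
$\mathcal T$ equal to $1$. This proves existence and uniqueness, and shows how to
compute the matrix.

For $i\in I$ and $j\notin I$, the path from $i$ to $j$ in $\mathcal T$ has an odd
number of edges, say $e_1,\dots,e_{2a+1}$. The factors $p_I$ cancel, and
\[ a_{ij}=\pm\,p_{I_{ij}}\,
 \frac{p_{I_{e_2}}p_{I_{e_4}}\cdots p_{I_{e_{2a}}}}
      {p_{I_{e_1}}p_{I_{e_3}}\cdots p_{I_{e_{2a+1}}}}. \]
Apply this formula to the Poincar\'e bundle over the local rings of $J_K$. It
shows that $a_{ij}$ is a rational function with poles bounded by $\Sigma$.
Finally, if $z$ and $z'$ have a common code $W$, then $1\in(W:W)$. By
Lemma~\ref{lem:codes}(ii) the bundle $z'\otimes z^{-1}$ has a nonzero section, so
$z=z'$.
\end{proof}

\section{Computing the division cover}\label{sec:cover}

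This section proves Theorem~\ref{thm:core}. The word \emph{polynomial} means
$(s\size)^{O(1)}$.

Choose a coordinate $X_a$ that does not vanish at $P_0$, and put $x_b=X_b/X_a$.
One of the functions $x_b-x_b(P_0)$ is a local parameter $t$ at $P_0$, and the
Jacobian matrix of the quadrics tells us which. As $\pr$ is \'etale, $t$ is also
a local parameter at $\eta_0\in Y(K)$. We obtain an embedding
$K(Y)\subset K((t))$, and $K(Y)/K(t)$ is separable of degree
\[ \nu\le\nu_0:=d\ell^r. \]

We call the functions $x_b\circ\pr$ and $a_{ij}\circ Q$ on $Y$ the
\emph{generators}. Since $Q(\eta_0)=0\notin\Sigma$, the divisor
\[ E=\pr^*\div(X_a)+Q^*\Sigma \]
is well defined and misses $\eta_0$. All generators lie in $H^0(Y,\OO(E))$, and
Proposition~\ref{prop:cover} gives
\[ \deg E\le\varepsilon:=\ell^r(d+sw^2d^2). \]

The generators do generate $K(Y)$. The $x_b$ generate $K(C)$, over which $K(Y)$
is separable. Two distinct $K(C)$-embeddings of $K(Y)$ in an algebraic closure
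give two distinct points of $U$, which the $a_{ij}$ separate.

\subsection{Division in the formal group}

\begin{lemma}\label{lem:expand}
The generators can be computed modulo $t^N$ in $(s\size N)^{O(1)}$ operations.
\end{lemma}

\begin{proof}
Let $R=K[t]/(t^N)$. The expansion at $\eta_0$ defines a point
$(P_N,Q_N)\in Y(R)$ that reduces to $(P_0,0)$. Newton iteration on the equations
of $C$ gives $P_N$. Using Proposition~\ref{prop:law} we then compute a code of
\[ \sum_ic_i[\Gamma_i]\AJ(P_N)=\ell Q_N. \]

The point $Q_N$ lies in the kernel of $J(R)\to J(K)$. The powers of $t$ filter
this kernel, with $N-1$ quotients isomorphic to the additive group $K^g$. So the
kernel is killed by $p^N$. Choose $0<\ell'<p^N$ with $\ell\ell'\equiv1\bmod p^N$.
Then
\[ Q_N=\ell'\cdot(\ell Q_N), \]
which takes $O(N\log p)$ additions. As $Q_N$ reduces to $0$, it lies in $U(R)$.
The entries of its normal form are the expansions of the $a_{ij}\circ Q$.
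\end{proof}

\subsection{Recovering the function field}

We fix the polynomially bounded quantities
\[ \delta=2\nu_0\varepsilon,\qquad N=\delta(\nu_0+1)+1. \]

\begin{lemma}\label{lem:relations}
Let $\varphi_0,\dots,\varphi_j\in H^0(Y,\OO(2\nu_0E))$, with
$\varphi_1,\dots,\varphi_j$ linearly independent over $K(t)$.
\begin{itemize}
\item[(i)] If $u_i\in K[t]$ have degree at most $\delta$ and
$\sum u_i\varphi_i\equiv0\bmod t^N$, then $\sum u_i\varphi_i=0$.
\item[(ii)] If $\varphi_0$ lies in the $K(t)$-span of the other $\varphi_i$, then
there is such a relation with $u_0\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sum has at most $\delta+\delta\nu<N$ poles, counted with multiplicity, and
it vanishes to order at least $N$ at $\eta_0$.

(ii) View $t$ as a morphism $Y\to\P^1$. The $\varphi_i$ define a map of vector
bundles
\[ \OO_{\P^1}^{\,j+1}\longrightarrow t_*\OO(2\nu_0E) \]
of rank $j\le\nu$. Its kernel is $\OO(-\delta')$ for some $\delta'\ge0$, and this
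gives a nontrivial relation with coefficients of degree at most $\delta'$. Its
image is locally free, hence isomorphic to $\bigoplus_{i=1}^j\OO(e_i)$ with
$\sum e_i=\delta'$. By adjunction each summand gives a nonzero map
$t^*\OO(e_i)\to\OO(2\nu_0E)$, so $\nu e_i\le\delta$. Therefore
$\delta'\le j\delta/\nu\le\delta$. Independence of $\varphi_1,\dots,\varphi_j$
forces $u_0\ne0$.
\end{proof}

A linear system over $K$ of polynomial size thus decides whether $\varphi_0$ is
in the span, and finds its coordinates if it is.

We build a basis of $K(Y)$ over $K(t)$ as follows. Start with $\varphi_1=1$.
Whenever the product of a listed element and a generator is independent of the
list, append it. When this stops, the span contains $1$ and is stable under all
generators, so it is $K(Y)$. We obtain a basis $\varphi_1,\dots,\varphi_\nu$ of
monomials of degree less than $\nu$ in the generators.

Every function tested, and every product $\varphi_i\varphi_j$, lies in
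$H^0(\OO(2\nu_0E))$. So Lemmas~\ref{lem:expand} and~\ref{lem:relations} give, in
polynomially many operations, the basis, its multiplication table and the
coordinates of the generators. All these coefficients are quotients of
polynomials of degree at most $\delta$.

\subsection{Specialization}

Let $\Delta\in K[t]$ be the product of their denominators and of the numerator of
$\det(\Tr(\varphi_i\varphi_j))$. It is nonzero by separability, and its degree is
polynomial. The ring $\bigoplus_iK[t,1/\Delta]\varphi_i$ is finite \'etale over
$K[t,1/\Delta]$ and has fraction field $K(Y)$. It is therefore the integral
closure of $K[t,1/\Delta]$ in $K(Y)$.

Let $t_1\in K$ with $\Delta(t_1)\ne0$. Setting $t=t_1$ in the multiplication
table gives the coordinate ring $A(t_1)$ of the fibre $t^{-1}(t_1)\subset Y$. It
is an \'etale $K$-algebra of dimension $\nu$, and we know the images of the
generators in it.

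Call $t_1$ \emph{good} if this fibre misses $E$. All but at most $\varepsilon$
values are good. At a geometric point $\eta$ of a good fibre we have
$Q(\eta)\in U$, and the generators give the coordinates of $\pr(\eta)$ and a code
of $Q(\eta)$.

\subsection{The action of Frobenius}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Suppose first that $t_1$ is good. For a monic irreducible $u\in\F_\ell[X]$ of
degree at most $r$, let $\mu_u$ be its multiplicity in the characteristic
polynomial of $\pi^\kappa$ on $V$. Let $n_u$ be the number of pairs
$(\eta,\eta')$ of geometric points of $t^{-1}(t_1)$ such that
\begin{equation}\label{eq:test}
 \pr(\eta)=\pr(\eta')\quad\text{and}\quad
 u(\pi^\kappa)^r\bigl(Q(\eta)-Q(\eta')\bigr)=0.
\end{equation}
The fibre of $t$ is a union of fibres of $\pr$. Fix one of the $\nu$ points
$\eta$. As $\eta'$ runs through the fibre of $\pr$ containing $\eta$, the
difference $Q(\eta)-Q(\eta')$ runs once through $V$, by
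Proposition~\ref{prop:cover}(ii). Hence
\[ n_u=\nu\,\ell^{\mu_u\deg u}. \]
There are fewer than $2\ell^r$ polynomials $u$, so it suffices to compute each
$n_u$.

For a single pair, Proposition~\ref{prop:law} tests \eqref{eq:test} in
polynomially many operations in $\bar K$. We run this test on all pairs at once,
in the \'etale algebra $A=A(t_1)\otimes_KA(t_1)$, as in \cite{D5}. When the test
asks whether an element $a$ is zero, we use linear algebra to split
\[ A=A/aA\times A/\mathrm{Ann}(a). \]
The element $a$ is zero in the first factor and invertible in the second, and we
continue in each nonzero factor. There are never more than $\nu^2$ branches. The
number $n_u$ is the sum of the dimensions over $K$ of the branches in which the
test succeeds.

We do not know which $t_1$ are good. By (A3) we can find $2\varepsilon+1$ values
with $\Delta(t_1)\ne0$, and we run the procedure on each. For a value that is not
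good, it performs linear algebra of the same size and may return a wrong answer
or none. A majority of the values are good, so the majority answer is correct.
\end{proof}

\section{Computational aspects}\label{sec:aspects}

\subsection{Working in an unspecified field}

Constructing $K$ and points on $C$ would normally require factoring polynomials
over $k$. A deterministic factoring algorithm over prime fields was recently
announced \cite{OAI}, but we do not need it.

\begin{lemma}\label{lem:lazy}
Let $A\ne0$ be a finite commutative $k$-algebra, given by its multiplication
table. Consider an algorithm with inputs in $A$ that stops after at most $M$
operations over every residue field of $A$. Its execution over some residue
field can be simulated in $M(\dim A\cdot\log q)^{O(1)}$ bit operations.
\end{lemma}

\begin{proof}
Compute in $A$, preceding each division by a zero test. When $a$ is tested,
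answer ``nonzero'' if $a$ is a unit. Otherwise replace $A$ by the nonzero algebra
$A/aA$ and answer ``zero''. At every moment the execution so far is correct over
every residue field of the current algebra.
\end{proof}

\subsection{Finding points}

\begin{lemma}\label{lem:points}
Let $B\ge d$. In $(B\log q)^{O(1)}$ bit operations we can construct a finite
commutative $k$-algebra $A_B\ne0$, an element $\xi\in A_B$ and a point
$P\in C(A_B)$ such that, in every residue field, both $\xi$ and $P$ have more
than $B$ conjugates over $k$.
\end{lemma}

\begin{proof}
As in \cite{AKS}, let $\varpi$ be the least prime not dividing
$p\prod_{i\le B}(q^i-1)$. Chebyshev's estimate gives $\varpi=O(B^2\log q)$. The
algebra $k'=k[\xi]/(1+\xi+\dots+\xi^{\varpi-1})$ is a product of fields, and in
each of them $\xi$ has degree greater than $B$ over $k$.

Let $D\subset C_{k'}$ be the fibre above $\xi$ of the nonconstant function
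$X_1/X_0$. Let $A_B$ be its coordinate ring and $P$ the tautological point. Over
each factor of $k'$, the divisor $D$ is nonzero and has degree at most $d$. Its
points have degree greater than $B\ge d$ over $k$, so they are not zeros of $X_0$.

It remains to compute $A_B$. For $i\ge2$ we have $\deg L^i(-D)>2g-2$, so the map
\[ H^0(L^i)\otimes k'\longrightarrow A_B,\qquad v\longmapsto v/X_0^i \]
is surjective. Also $\div(X_1-\xi X_0)=D+D_0$ with $0\le D_0\le\div(X_0)$. Hence
the kernel consists of the $v$ with
$X_0v\in(X_1-\xi X_0)\bigl(H^0(L^i)\otimes k'\bigr)$. Taking $i=2$ and $i=4$, we
obtain a basis of $A_B$ and its multiplication table by linear algebra.
\end{proof}

\begin{prop}\label{prop:aux}
Let $A_0\ne0$ be a finite commutative $k$-algebra. Suppose that the forms defining
the $\Gamma_i$ have coefficients in $A_0$ and give a valid input to
Theorem~\ref{thm:core} over each residue field. Then the theorem can be applied
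without auxiliary data, over an extension $K$ of some residue field of $A_0$, in
$(\size\dim A_0)^{O(1)}$ bit operations. The same $K$ can be used for several
choices of the $c_i$ and of $\kappa$, with $\size$ the largest of their sizes.
\end{prop}

\begin{proof}
Let $s_0=\dim A_{5d}=(d\log q)^{O(1)}$, and let $B$ be the least integer exceeding
both $wds_0$ and $(s_0\size)^{c_0}$. Let $K$ be any residue field of
$A=A_0\otimes A_{5d}\otimes A_B$.

The Frobenius orbit of the point from $A_{5d}$ has length $s$ with $5d<s\le s_0$,
which gives (A1). By Lemma~\ref{lem:norm}, at most $wds$ points $P$ have some
$(P,Z_j)$ on some $\Gamma_i$. So one of the first $B$ conjugates of the point
from $A_B$ satisfies (A2), and we find it by evaluating the forms. The conjugates
of $\xi\in A_B$ give (A3). Now apply Lemma~\ref{lem:lazy} to the whole computation.
\end{proof}

\subsection{Choice of primes}

\begin{lemma}\label{lem:linnik}
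For $m\ge1$ and $B\ge2$ there are $B$ primes $\ell\ne p$ with
$\ell\equiv1\bmod m$ and $\ell\le(mB)^{O(1)}$.
\end{lemma}

\begin{proof}
By Linnik's theorem \cite{Lin} there is an absolute constant $c$ such that, for
all $a\ge2$, some prime $\ell\le a^c$ is congruent to $1$ modulo $a$. Apply this
with $a=m\varpi$ for each prime $\varpi\le X$. A given $\ell$ arises at most
$c\log_2(mX)$ times, because $\varpi$ divides $\ell-1$. Taking for $X$ a large
constant multiple of $(mB)^2$ yields at least $B+1$ distinct primes.
\end{proof}

\section{Zeta functions and $L$-functions}\label{sec:zeta}

\subsection{Superelliptic curves}

Let $G$ be a group of automorphisms of $C_K$, given by matrices and stable under
the map $\sigma\mapsto\sigma^{(q)}$ that raises the entries to the $q$-th power.
Extend this map linearly to $\F_\ell[G]$. Since $\pi\sigma=\sigma^{(q)}\pi$, we
have $\pi(eJ[\ell])=e^{(q)}J[\ell]$ for $e\in\F_\ell[G]$. Let $\mathcal E$ be a
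set of orthogonal idempotents that is permuted by $e\mapsto e^{(q)}$. Then $\pi$
permutes cyclically the summands $eJ[\ell]$ belonging to each orbit, so
\begin{equation}\label{eq:orbits}
 \det\Bigl(1-T\pi\Bigm|\bigoplus_{e\in\mathcal E}eJ[\ell]\Bigr)
 =\prod_e\det\bigl(1-T^{\kappa_e}\pi^{\kappa_e}\mid eJ[\ell]\bigr).
\end{equation}
On the right, $e$ runs over representatives of the orbits and $\kappa_e$ is the
length of the orbit. Each factor is an instance of Theorem~\ref{thm:core}, with
$\beta$ a lift of $e$ and the $\Gamma_i$ the graphs of the elements of $G$.

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Take the model of Proposition~\ref{prop:model} and $A_0=k[\zeta]/(\Phi_m(\zeta))$,
where $\Phi_m$ is the cyclotomic polynomial. Let $G=\langle\sigma\rangle$, so that
$\sigma^{(q)}=\sigma^q$. For a prime $\ell\ne p$ with $\ell\equiv1\bmod m$, the
orthogonal idempotents
\begin{equation}\label{eq:idem}
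 e_a=\frac1m\sum_{j=0}^{m-1}a^{-j}\sigma^j\qquad(a\in\F_\ell,\ a^m=1)
\end{equation}
have sum $1$ and are permuted by $e\mapsto e^{(q)}$. By Lemma~\ref{lem:eigen} we
may take $r=n$. So Proposition~\ref{prop:aux} and \eqref{eq:orbits}, with one
field $K$ for all orbits, give $P_C$ modulo $\ell$ in
$(mn\ell^n\log q)^{O(1)}$ bit operations. The result does not depend on $K$.

The coefficients of $P_C$ have $O(mn\log q)$ bits. By Lemma~\ref{lem:linnik},
enough primes for the Chinese remainder theorem lie below $(mn\log q)^{O(1)}$.
\end{proof}

\subsection{Artin $L$-functions}

We use R\'onyai's theorem \cite{Ron} that a semisimple $\F_\ell$-algebra can be
decomposed into minimal left ideals in deterministic time polynomial in its
dimension and in $\ell$. This gives a complete set of orthogonal primitive
idempotents.

\begin{proof}[Proof of Theorem~\ref{thm:artin}]
We may assume $r\le2g<d$. Let $\ell\ne p$ be a prime with $\ell\equiv1\bmod m$,
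and let $\lambda$ be a prime of $\Z[\zeta_m]$ above it. The completion at
$\lambda$ is $\Z_\ell$, and $\ell\nmid\#G$. The character of $\rho$ gives the
central idempotent of a block of $\Z_\ell[G]$, and this block is a matrix algebra
over $\Z_\ell$.

Compute a primitive idempotent $e$ in the reduction of the block. It lifts to an
idempotent $\tilde e$ of rank one, and $\tilde eT_\ell J\otimes\Q_\ell$ is
isomorphic to $\Hom_G(\rho,T_\ell J\otimes\Q_\ell)$, compatibly with $\pi$.
Therefore $\dim eJ[\ell]\le r$ and
\[ \det(1-T\pi\mid eJ[\ell])=L(\rho,T)\bmod\lambda. \]
Proposition~\ref{prop:aux}, with $A_0=k$ and $\kappa=1$, computes the left side.
Running through all $\lambda\mid\ell$ gives $L(\rho,T)$ modulo $\ell$.

All conjugates of its coefficients are at most $(4q)^{r/2}$ in absolute value. By
Cramer's rule, their coordinates in the power basis of $\Z[\zeta_m]$ have
$(dm\log q)^{O(1)}$ bits. We conclude by Lemma~\ref{lem:linnik} and the Chinese
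remainder theorem.
\end{proof}

\subsection{Real multiplication}

\begin{proof}[Proof of Theorem~\ref{thm:rm}]
Again assume $r\le2g$. Let $[\Gamma_1],\dots,[\Gamma_w]$ be the given basis, so
that $w\le2g$. Let $\Lambda$ be its $\Z$-span, $\mathfrak d$ its discriminant for
the trace form of $\mathcal F$, and $\OO$ the maximal order of $\mathcal F$. Then
$\mathfrak d\OO\subset\Lambda\subset\OO$ and $\log\mathfrak d=b^{O(1)}$.

Let $\mathcal P(T)$ be the determinant of $1-T\pi$ on $T_\ell J\otimes\Q_\ell$,
taken over $\mathcal F\otimes\Q_\ell$. For $j\ge0$ let $\alpha_j$ be the trace of
$\pi^j$ over this algebra. It satisfies
$\Tr(\gamma\alpha_j)=\Tr(\gamma\pi^j\mid T_\ell J\otimes\Q_\ell)$ for all
$\gamma\in\mathcal F$. The right side is rational and independent of $\ell$. So
$\alpha_j$ lies in $\mathcal F$ and is independent of $\ell$, and the same holds
for the coefficients of $\mathcal P$. The case $j=0$ shows that the component of
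$\mathcal P$ in $\mathcal F_i[T]$ has degree $2\dim J_i/[\mathcal F_i:\Q]\le r$.
The norm of $\mathcal P$ to $\Q[T]$ is $P_C$. Hence each coefficient $\alpha$ of
$\mathcal P$ lies in $\OO$, and $\mathfrak d\alpha\in\Lambda$ has length at most
\[ H=\mathfrak d\sqrt w\,(4q)^{r/2} \]
for the trace form, which is positive definite.

Let $\lambda$ be a prime of $\OO$ of degree one above a prime
$\ell\nmid p\mathfrak d$. Then $\Lambda\otimes\Z_\ell=\OO\otimes\Z_\ell$ is a
product of unramified extensions of $\Z_\ell$. The idempotent of
$\Lambda/\ell\Lambda$ attached to $\lambda$ therefore cuts out a subspace of
$J[\ell]$ of dimension at most $r$. Applied to this subspace,
Proposition~\ref{prop:aux} gives $\mathcal P$ modulo $\lambda$. Let
$\mathfrak a_X$ be the product of all such $\lambda$ with $\ell\le X$. In
$(dbX^r\log q)^{O(1)}$ bit operations we obtain each $\mathfrak d\alpha$ modulo the
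lattice $\Lambda\cap\mathfrak a_X$.

Double $X$ until the first vector of an LLL-reduced basis \cite{LLL} of this
lattice is longer than $2^{w+1}H$. All its nonzero vectors are then longer than
$(2^{w/2}+1)H$. Babai's algorithm \cite{Bab} finds, in a given coset, a vector at
most $2^{w/2}$ times as long as the shortest one. In our coset this vector must be
$\mathfrak d\alpha$. So we obtain $\mathcal P$, and with it $P_C$.

It remains to bound $X$. A nonzero element of $\mathfrak a_X$ has length at least
$\min_i\mathrm N(\mathfrak a_{X,i})^{1/w}$, where $\mathfrak a_{X,i}$ is the
component in $\mathcal F_i$. The algorithm therefore stops once each
$\mathfrak a_{X,i}$ has more than $w\log_2(2^{w+1}H)$ prime factors, which always
happens eventually. Under the Riemann hypothesis, the number of primes of
$\mathcal F_i$ of norm at most $X$ is
\[ \mathrm{Li}(X)+O\bigl(\sqrt X(\log\mathfrak d+w\log X)\bigr) \]
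by \cite[Th\'eor\`eme 4]{Ser}. At most $w\sqrt X$ of them have degree greater than
one, and at most $w\log_2(p\mathfrak d)$ divide $p\mathfrak d$. So the algorithm
stops with $X=(db\log q)^{O(1)}$.
\end{proof}

\section{Examples}

\subsection{Character sums}

Suppose that a primitive $m$-th root of unity $\zeta\in k$ is given. Define a
character $\chi$ of order $m$ by $\chi(u)=\zeta_m^a$ when $u^{(q-1)/m}=\zeta^a$,
and put $\chi(0)=0$.

\begin{coro}\label{cor:sums}
For $f$ as in Definition~\ref{def:super}, the sum
$\sum_{x\in k}\chi(f(x))\in\Z[\zeta_m]$ can be computed exactly in
$(mn\log q)^{O(n)}$ bit operations.
\end{coro}

\begin{proof}
Let $\rho(\sigma)=\zeta_m$. By Lemma~\ref{lem:eigen},
Proposition~\ref{prop:model} and Theorem~\ref{thm:artin}, we can compute
$L(\rho,T)$ within this bound. Its coefficient of $T$ is given by
\eqref{eq:artin}, in which only the fibres above $\P^1(k)$ contribute.

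If $x\in k$ and $f(x)\ne0$, the $m$ points above $x$ satisfy $FP=\sigma^aP$ with
$f(x)^{(q-1)/m}=\zeta^a$, so the fibre contributes $\chi(f(x))$. A ramified fibre
contributes $0$, because $\rho$ is nontrivial on its inertia group. The fibre at
infinity is unramified exactly when $m\mid\deg f$, and it then contributes
$\chi(c_f)$, which we subtract.
\end{proof}

Taking $f=x^a(1-x)^b(1-zx)^c$ gives the finite field analogues of Gauss's
hypergeometric function, in time polynomial in $m$ and $\log q$.

\subsection{Hyperelliptic curves with real multiplication}

Let $D_m$ be the Dickson polynomial, defined by $D_m(u+u^{-1})=u^m+u^{-m}$. The
following curves, of genus $(m-1)/2$, are studied in \cite{TTV}.

\begin{coro}\label{cor:ttv}
Let $m\ge3$ be odd with $p\nmid2m$, and let $c\in k$ with $c^2\ne4$. The zeta
function of $y^2=D_m(x)+c$ can be computed in $(m\log q)^{O(1)}$ bit operations.
\end{coro}

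\begin{proof}
Let $C$ be the curve $v^2=u(u^{2m}+cu^m+1)$, of genus $m$. The automorphisms
\[ \sigma(u,v)=(\zeta^2u,\zeta v),\qquad\tau(u,v)=(1/u,v/u^{m+1}) \]
generate a dihedral group of order $2m$. The model of
Proposition~\ref{prop:model} has coordinates $u^a$ for $a\le2m+1$ and $u^av$ for
$a\le m$. On these, $\sigma$ acts diagonally and $\tau$ by a permutation. Our
curve is $C/\langle\tau\rangle$, with $x=u+u^{-1}$ and $y=v/u^{(m+1)/2}$.

The quotient $C/\langle\sigma\rangle$ has genus one and two branch points. By
Lemma~\ref{lem:eigen}, the idempotents \eqref{eq:idem} have rank at most $2$ on
$J[\ell]$. Let $\mathcal E$ consist of $e_1(1+\tau)/2$ and of the elements
$(e_a+e_{1/a})(1+\tau)/2$ for $a\ne1$. These are orthogonal idempotents of rank
at most $4$, and they are permuted by $e\mapsto e^{(q)}$. Their sum $(1+\tau)/2$
projects onto the $\ell$-torsion of the Jacobian of $C/\langle\tau\rangle$. We
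conclude from \eqref{eq:orbits}, as in the proof of Theorem~\ref{thm:super}.
\end{proof}

\section{Outlook}

We have shown that a piece of the $\ell$-torsion of a Jacobian that is cut out by
explicit correspondences can be reached at a cost polynomial in its own order and
in the size of the input. We have not optimized the exponents or implemented the
algorithm.

The method does not remove the exponential dependence on $n$. For the smooth plane
curves $y^n=f(x)$, Theorem~\ref{thm:super} gives $(g\log q)^{O(\sqrt g)}$, while
for hyperelliptic curves it gives only $(g\log q)^{O(g)}$. Every Jacobian over
$\F_q$ does have the endomorphism $\pi$, and polynomials in $\pi$ often cut out
small subgroups of $J[\ell]$. But $\norm{\pi\circ\AJ}^2=gq$, so the degree bound of
Proposition~\ref{prop:cover} is then exponential in $\log q$. To treat all curves
in this way, one would need to describe the corresponding covers without their
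maps to $J$.

\end{document}
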